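# Universality of the $(\log t)^{2/3}$ law and of the Gaussian fixed point for two-dimensional driven lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider conservative exclusion dynamics on $\mathbb Z^2$ with general rates, started from a mixing Gibbs stationary measure. We make no product, gradient, monotonicity or symmetry assumption. If the flux has a non-zero second derivative, we prove that the diffusivity diverges like $(\log t)^{2/3}$, with the prefactor predicted by van Beijeren, Kutner and Spohn, and that the density fluctuation process converges on the corresponding anisotropic scales to a linear stochastic heat equation. If the second derivative vanishes, the same holds on the diffusive scale. The class contains every irreducible finite-range ASEP, the speed-change models of Quastel and Valkó, and driven dynamics for every high-temperature Gibbs measure. The proof uses no chaos decomposition. It combines a Liouville theorem on configuration space with a real-space construction of superdiffusive correctors.

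## 1 Introduction

On the Euler scale, a driven lattice gas is described by a conservation law $\partial_t\rho+\nabla\cdot j(\rho)=0$. Van Beijeren, Kutner and Spohn [vBKS85] predicted that in dimension two the fluctuations around a constant profile are universal. Whenever $j''(\rho)\neq0$, the diffusivity in the direction of $j''(\rho)$ should grow like $(\log t)^{2/3}$. The prefactor should depend only on $j''(\rho)$, the compressibility and a transverse diffusivity.

For particle systems, the known results concern Bernoulli measures. Superdiffusivity of the ASEP was proved in [LQSY04], and Yau [Yau04] identified the exponent $2/3$, in a Tauberian sense, for one nearest-neighbour model. Recently Moulard [Mou26] obtained the exact prefactor and the Gaussian scaling limit for the ASEP with uniaxial asymmetry. For general speed-change rates, Quastel and Valkó [QV13] proved Tauberian bounds of orders $(\log t)^{1/2}$ and $\log t$, and left the exponent and the Gaussian limit open. All these works rely on the decomposition of $L^2$ of a product measure by degree.

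Here we prove the full prediction for general dynamics with a mixing Gibbs stationary measure.

### 1.1 The model

Let $H$ be a translation invariant interaction of range $l_0$ on $\{0,1\}^{\mathbb Z^2}$, and let $\nu_\theta$ be the Gibbs measure with formal weight $\exp(-H+\theta\sum_x\eta_x)$.

**Assumption 1.** $H$ is completely analytic in the sense of Dobrushin and Shlosman [DS87], uniformly over real, site-dependent external fields.

This holds for every sufficiently weak interaction. We fix $\rho\in(0,1)$ and shift the chemical potential so that $\nu:=\nu_0$ has density $\rho$. The compressibility is $\chi=\sum_x\mathrm{Cov}_\nu(\eta_0,\eta_x)$.

Let $\Lambda_r=[-r,r]^2\cap\mathbb Z^2$. A function is *quasi-local* if, for every $r$, it is uniformly within $Ce^{-cr}$ of a function supported in $\Lambda_r$. We consider the generator
$$LF=\sum_bc_b\nabla_bF,\qquad\nabla_bF(\eta)=F(\eta^b)-F(\eta),$$
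where $b=\{x,y\}$ runs over pairs with $|x-y|\le l_0$, and $\eta^b$ is obtained by exchanging $\eta_x$ and $\eta_y$.

**Assumption 2.** The rates $c_b\ge0$ are translation covariant and quasi-local, and every $\nu_\theta$ is invariant. There is a set of vectors generating $\mathbb Z^2$ such that $c_b(\eta)+c_b(\eta^b)\ge c>0$ whenever $y-x$ belongs to it and $\eta_x\ne\eta_y$.

Writing $\sum^*$ for a sum over bonds modulo translations, the flux and the characteristic velocity are
$$j(\rho)=\sum\nolimits^*_{b=\{x,y\}}(y-x)\,\nu[c_b(\eta_x-\eta_y)],\qquad v=j'(\rho).$$
If $j''(\rho)\ne0$, let $\mathfrak e=j''(\rho)/|j''(\rho)|$, let $\mathfrak f\perp\mathfrak e$ be a unit vector, and set $S_t=(\log t)^{1/3}\mathfrak e\mathfrak e^T+\mathfrak f\mathfrak f^T$. If $j''(\rho)=0$, set $S_t=\mathrm{Id}$.

### 1.2 Main results: sharp diffusivity and invariance principle

The process $(\eta_t)$ is always started from $\nu$. Its diffusivity is
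$$D(t)=\frac1{\chi t}\sum_x(x-tv)(x-tv)^T\,\mathrm{Cov}(\eta_t(x),\eta_0(0)).$$

**Theorem 1.1 (Sharp diffusivity asymptotics).** *As $t\to\infty$, $S_t^{-1}D(t)S_t^{-1}$ converges to a positive definite matrix $D^{\lim}$. If $j''(\rho)\neq0$, then*
$$D^{\lim}=d^{\lim}\,\mathfrak e\mathfrak e^T+D_\perp\,\mathfrak f\mathfrak f^T,\qquad d^{\lim}=\Big(\frac{3\,\chi\,|j''(\rho)|^2}{8\pi\sqrt{D_\perp}}\Big)^{2/3}.$$

In particular, the transverse Green–Kubo coefficient $D_\perp=\lim_t\mathfrak f\cdot D(t)\mathfrak f$ exists and lies in $(0,\infty)$. With $\Sigma_\tau=\sqrt\tau S_\tau$, define
$$Y^\tau_t(\varphi)=(\chi\det\Sigma_\tau)^{-1/2}\sum_x(\eta_{\tau t}(x)-\rho)\,\varphi\big(\Sigma_\tau^{-1}(x-\tau tv)\big).$$

**Theorem 1.2 (Invariance principle).** *As $\tau\to\infty$, $Y^\tau$ converges in law in $D(\mathbb R_+,\mathcal S'(\mathbb R^2))$ to the solution, started from spatial white noise, of*
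$$\partial_tY=\tfrac12\nabla\cdot D^{\lim}\nabla Y+\nabla\cdot(D^{\lim})^{1/2}\dot W,$$
*where $\dot W$ is a vector-valued space-time white noise.*

For the ASEP with drift $\mathfrak w$ we have $\chi=\rho(1-\rho)$ and $j''=-2\mathfrak w$, so $d^{\lim}$ agrees with the constant of [Mou26]. The theorems apply to all two-dimensional models of [QV13], and to many with correlated stationary states.

**Proposition 1.3.** *For every sufficiently weak interaction, such as the high-temperature Ising model, there are nearest-neighbour exchange rates satisfying Assumption 2 with $j(\rho)=c\,\chi(\rho)e_1$ and $c>0$. For these, $j''(\rho)\ne0$ except at isolated densities.*

We do not treat dynamics whose stationary measure is not known to be Gibbs, such as the driven Katz–Lebowitz–Spohn model. We obtain no rate of convergence.

### 1.3 Main novelties

Two difficulties arise beyond the uniaxial ASEP.

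* *The transverse diffusivity is renormalised.* One has to solve a non-gradient cell problem for a generator with no sector condition and no grading. We do this through a Liouville theorem for harmonic closed forms. A Caccioppoli inequality at scale $\ell$ loses a factor $\sqrt{\log\ell}$, while a Hardy inequality gains a factor that is square summable over dyadic scales. This is just enough.
* *There is no Fock space in which to write a resolvent Ansatz.* We build the corrector in real space from truncated Green functions, which are constant near the origin. The factors in each product then have distant supports, so mixing replaces orthogonality.

### 1.4 Relation with the literature

The Gaussian fixed point was found for the stochastic Burgers equation in [CMT25], and for general nonlinearities with a Gaussian invariant measure in [CKM26]. The hierarchical form of our corrector, and the contraction in Section 4.3, are real-space versions of the Ansatz and the recursive replacement lemma of [CMT25, Mou26]. Iterated two-scale expansions for critical random drifts appear in [CMOW25, ABRK24].

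Fluctuation–dissipation relations go back to [LY97, CLO01] for the ASEP in $d\ge3$. Closed forms come from Varadhan's non-gradient method, developed for reversible Gibbs lattice gases in [VY97]. Localisation by conditional expectations gives Caccioppoli inequalities for reversible systems in [GGM22, FGW24]. The dyadic argument of Lemma 2.2 is in the spirit of [GJ14].

### Organisation of the paper

Section 2 collects the static tools. Section 3 solves the cell problem, and Section 4 constructs the superdiffusive corrector. Sections 5 and 6 prove Theorems 1.2 and 1.1. The appendix contains two computations in the canonical ensemble.

### Notations

$E$ and $\|\cdot\|_p$ refer to $\nu$, and $\|\cdot\|=\|\cdot\|_2$. For deterministic kernels, $\|\cdot\|_p$ is the $\ell^p$ norm. We write $E_A=E[\,\cdot\,|\mathcal F_A]$ for the conditional expectation given the sites of $A$. The $\sigma$-algebra $\mathcal G_B$ is generated by the number of particles in $B$ and the configuration outside $B$.

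Let $u=\eta_0-\rho$. We write $F_x$ for the translate of $F$ by $x$, and $F(a)=a*F=\sum_xa(x)F_x$. Set $\partial_iF=F_{e_i}-F$ and $\partial_i^*F=F_{-e_i}-F$, and likewise for kernels, so that $(\partial_iF)(a)=F(\partial_i^*a)$. Finally,
$$[F]=\sup_a\|F(a)\|/\|a\|_2,\qquad\Delta_xF=F|_{\eta_x=1}-F|_{\eta_x=0}.$$

## 2 Preliminaries

### 2.1 Mixing

We use the following standard consequences of Assumption 1.

**(M1)** [DS87] Let $\mu_\theta,\mu'_\theta$ be Gibbs measures whose domains and boundary conditions agree within distance $t$ of a finite set $B$. For complex $|\theta|\le\theta_0$ and any configuration $\varsigma$ on $B$, $\log\mu_\theta(\varsigma)$ is analytic and
$$|\log\mu_\theta(\varsigma)|\le C|B|,\qquad|\log(\mu_\theta(\varsigma)/\mu'_\theta(\varsigma))|\le C|B|e^{-ct}.$$

**(M2)** [SZ92] In any finite set with any boundary condition, $\mathrm{Var}(F)\le C\sum_yE(\Delta_yF)^2$.

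**(M3)** [LuY93, CM00a] In a square of side $r$, with any boundary condition and particle number, $\mathrm{Var}(F)\le Cr^2\sum_bE(\nabla_bF)^2$, the sum being over nearest-neighbour bonds.

Reveal blocks of side $\ell$ one at a time, and use (M1) and Burkholder's inequality. For $F$ centred and supported in $\Lambda_\ell$, and $p\ge2$, this gives
$$\|F(a)\|_p\lesssim\sqrt p\,\ell\,\|F\|_p\|a\|_2.\tag{2.1}$$

### 2.2 Jets and flows

Let $J_k(F)$ be the $k$-th Taylor coefficient of $\theta\mapsto\nu_\theta(F)$ at $0$. Let $\mathcal C_n$ be the space of quasi-local functions with $J_0=\dots=J_n=0$. *Conditional jets* are defined in the same way from $\nu_\theta(F|\mathcal F_W)$.

With $p_x=\nu(\eta_x=1\,|\,\text{other sites})$, put
$$\sigma_x=\frac{\eta_x-p_x}{p_x(1-p_x)}.$$
This function is local, $E[\sigma_xF]=E[\Delta_xF]$, and $\nu_\theta(\sigma_x\,|\,\text{other sites})=\theta+O(\theta^2)$. Thus, for distant $x,y\notin W$, the conditional jets $(J_0,J_1,J_2)$ of $\sigma_x\sigma_y$ are exactly $(0,0,1)$.

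**Lemma 2.1.** *Let $W\subset\mathbb Z^2$, possibly empty. Let $B\subset B'$ be squares in $W^c$ of sides $\ell$ and $r\ge C_0\ell$, with $\mathrm{dist}(B,(B'\cup W)^c)\ge r/4$. Let $g$ be supported in $B\cup W$. Its conditional jets satisfy $\|J_k(g)\|\lesssim\ell^k\|g\|$. If they vanish up to order $n$, then*
$$\|E[g|\mathcal G_{B'}]\|\lesssim(\ell/r)^{n+1}\|g\|.$$
*If they all vanish, the bound is $Ce^{-cr}\|g\|$.*

The proof is in Appendix A.1.

A *flow* is a family of functions $\Phi=(\Phi_b)$ indexed by nearest-neighbour bonds. Its divergence is $\nabla^*\Phi=\sum_b\nabla_b^*\Phi_b$, with adjoints taken in $L^2(\nu)$. The operator $\nabla_b^*$ is local and is also the adjoint under each $\nu_\theta$, so all jets of a divergence vanish. If $G$ does not depend on the sites of the bonds used by $\Phi$, then $G\,\nabla^*\Phi=\nabla^*(G\Phi)$.

We set $\|\Phi\|^2=\sum_b\|\Phi_b\|^2$ and $|\Phi|_1=\sum_b\|\Phi_b\|$, and define $[\Phi]$ as for functions. The stationary flow $\bar\Phi$ is the sum of all translates of $\Phi$, with norm $\|\bar\Phi\|^2=\sum^*\|\bar\Phi_b\|^2$. We have $\|\bar\Phi\|\le[\Phi]\le|\Phi|_1$.

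**Lemma 2.2.** *Let $n\in\{1,2\}$, let $g\in\mathcal C_n$ be supported in $\Lambda_\ell$, and let $r\ge\ell$. Then $g=\nabla^*\Phi+g'$, with $\Phi$ and $g'$ supported in $\Lambda_r$, and*
$$\|g'\|\lesssim(\ell/r)^{n+1}\|g\|,\qquad|\Phi|_1\lesssim\ell^2\|g\|\,\log(2r/\ell)^{2-n}.$$
*The same holds conditionally on a half-plane, with squares resting on its boundary. For $g=\partial_iu$ or $\partial_i\sigma$, we have $\|g'\|\lesssim e^{-cr}$.*

*Proof.* Let $g_k=E[g|\mathcal G_{\Lambda_{2^k\ell}}]$. By (M3), $g_k-g_{k+1}$ is the divergence of a flow with $|\Phi|_1\lesssim4^k\ell^2\|g_k\|$. Sum over $k$ and use Lemma 2.1. ∎

The lemma extends to quasi-local $g\in\mathcal C_n$. Indeed, such a $g$ is a sum of elements of $\mathcal C_n$ supported in $\Lambda_{2^k}$, with norms $O(e^{-c2^k})$. To see this, truncate and correct the jets with $1$, $\sigma_0$ and $\sigma_0\sigma_y$.

### 2.3 Currents and correctors

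Route long jumps along fixed paths, and let $\mathcal J^i$ be the resulting current through $\{0,e_i\}$. Set
$$w^i=\mathcal J^i-j^i(\rho)-\tfrac12v_i(u+u_{e_i}),\qquad\mathcal L=L+\tfrac12\sum_iv_i(\partial_i-\partial_i^*).$$
Then $\mathcal Lu=\sum_i\partial_i^*w^i$, $w\in\mathcal C_1$, and $J_2(w)=\frac12\chi^2j''(\rho)$.

Given a centred local $Q=(Q^1,Q^2)$ and a matrix $D$, define
$$R=w+\tfrac12D\partial u+\mathcal LQ,\qquad Z(\varphi)=u(\varphi)+Q(\partial\varphi).$$
With $\Delta_D=-\sum_{i,k}D_{ik}\partial_k^*\partial_i$, we have
$$\mathcal LZ(\varphi)=\tfrac12u(\Delta_D\varphi)+R(\partial\varphi).\tag{2.2}$$

For $\zeta\in\mathbb R^2$, consider the formal sum $X_\zeta=\sum_x((\zeta\cdot x)u_x+\zeta\cdot Q_x)$. Let $\langle X_\zeta,g\rangle$ be its covariance with $g$, and set $\mathsf G[\zeta]=\sum^*E[c_b(\nabla_bX_\zeta)^2]$. By Assumption 2 and a path argument, the Dirichlet form of $L$ dominates the nearest-neighbour one. Hence
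$$|\langle X_\zeta,\nabla^*\Phi\rangle|\lesssim\mathsf G[\zeta]^{1/2}\|\bar\Phi\|.\tag{2.3}$$
If $g$ and $Q$ are supported in $\Lambda_r$ and $[Q]\le r$, then (M1) gives $|\langle X_\zeta,g\rangle|\lesssim|\zeta|r^2\|g\|$.

**Lemma 2.3.** *We have $\mathsf G[\zeta]=\chi\,\zeta\cdot D\zeta-2\langle X_\zeta,\zeta\cdot R\rangle$. Moreover $\mathsf G[\zeta]\ge c|\zeta|^2$, uniformly in $Q$.*

*Proof.* The operator $\mathcal L-L$ is antisymmetric, so
$$\sum_bE[c_b(\nabla_bZ(\varphi))^2]=-2E[Z(\varphi)\,(w+\mathcal LQ)(\partial\varphi)].$$
Take $\varphi(\delta\,\cdot)$, let $\delta\to0$, and use $w+\mathcal LQ\in\mathcal C_1$. The matrices $\int\nabla\varphi\nabla\varphi^T$ span the symmetric matrices, so $\mathsf G[\zeta]=-2\langle X_\zeta,\zeta\cdot(w+\mathcal LQ)\rangle$. Now $\langle X_\zeta,\partial_iu\rangle=\chi\zeta_i$. This gives the identity, and with (2.3) and Lemma 2.2 it gives the lower bound. ∎

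### 2.4 Roadmap

By (2.2), we want $Q$ and $D$ such that $R$ is close to the divergence of a small flow. For a component of $w$ that lies in $\mathcal C_2$, a fixed local corrector achieves this (Section 3). The component $\mathfrak e\cdot w$ leaves a quadratic remainder. We push it to larger and larger scales, and each scale increases $\mathfrak e\cdot D\mathfrak e$ by an explicit amount (Section 4).

## 3 The fluctuation–dissipation relation for currents without curvature

**Theorem 3.1.** *For every $g\in\mathcal C_2$ there is $d\in\mathbb R^2$ with the following property. For every $\varepsilon>0$ there is a centred local $Q$ such that, for all large $r$,*
$$g+\tfrac12d\cdot\partial u+\mathcal LQ=\nabla^*\Phi^r+g^r,\qquad\|\bar\Phi^r\|\le\varepsilon,\quad|\Phi^r|_1\le C_\varepsilon,\quad\|g^r\|\le C_\varepsilon r^{-3}.$$
*Here $\Phi^r$ is supported in $\Lambda_r$, and so is $g^r$ up to an exponentially small quasi-local error.*

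### 3.1 Reduction to a Liouville theorem

Let $\mathfrak F$ be the Hilbert space of stationary flows, and let $\mathfrak N$ be the closure of $\{\bar\Phi:\Phi\text{ local},\ \nabla^*\Phi=0\}$. For local $g\in\mathcal C_2$, take a local flow with divergence $g-E[g|\mathcal G_{\Lambda_r}]$. Its class in $\mathfrak F/\mathfrak N$ depends only on $g$ and $r$. By Lemma 2.2 it converges as $r\to\infty$, to a limit $\{g\}$.

The map $g\mapsto\{g\}$ is linear and translation invariant, and extends to $\mathcal C_2$. It sends $\nabla^*\Phi$ to $\bar\Phi$, and $\|\{g\}\|\lesssim\ell^2\|g\|$ if $g$ is supported in $\Lambda_\ell$.

Moreover, $\{\partial_ig\}=0$ for $g\in\mathcal C_1$. Indeed, take $g'$ from Lemma 2.2 and a probability kernel $a$ of width $r$ with $\|\partial a\|_1\lesssim1/r$. Then $\{\partial_ig\}=\{a*\partial_ig'\}=O(r^2\cdot r^{-1}\cdot r^{-2})$.

**Proposition 3.2.** *Let $\xi\in\mathfrak N^\perp$, and write $\xi(g)=\langle\xi,\{g\}\rangle$. If $\xi(\partial_iu)=0$ for $i=1,2$ and $\xi(\mathcal LQ)=0$ for every local $Q$, then $\xi=0$.*

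This implies Theorem 3.1. The sum of the closure of $\{\{\mathcal LQ\}\}$ and the span of the $\{\partial_iu\}$ is closed, so it is all of $\mathfrak F/\mathfrak N$. Choose $d$ and $Q$ accordingly, apply Lemma 2.2, and add a fixed divergence-free local flow.

We now prove the proposition, assuming $\|\xi\|\le1$. Note that $\xi(\partial_iF)=0$ and $\xi(LF)=0$ for all local $F$.

Let $\ell$ be a large power of $2$. Let $a_\ell'$ and $a_\ell$ be the uniform probabilities on $\Lambda_{\ell/2}$ and $10\ell e_1+\Lambda_{\ell/2}$. Extend $\xi$ linearly to all quasi-local functions by
$$\xi(1)=\xi(\sigma_0)=\xi(\sigma(a_\ell)\sigma(a'_\ell))=0.$$
The extension is translation invariant. The extensions for $\ell$ and $2\ell$ differ by $O(1)J_2$. Subtracting jets, we get
$$|\xi(g)|\lesssim\ell^2\|g\|\qquad\text{for $g$ supported in }\Lambda_{100\ell},\tag{3.1}$$
and polynomial bounds on larger boxes.

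For finite $A$, let $U_A\in L^2(\mathcal F_A)$ represent $\xi$. This family is a translation covariant martingale, and $\nabla_bU_A=E_A\xi_b$ for nearest-neighbour bonds well inside $A$. Put
$$U=U_{\Lambda_{100\ell}},\qquad\omega=\sqrt{\log\ell},\qquad\ell_*=(\log\ell)^2,\qquad\mathbb H_s=\{x_1\le s\}\cap\Lambda_\ell.$$
The lemmas below hold equally around any point of $\Lambda_\ell$, and for the four orientations of the half-plane.

### 3.2 One- and two-particle estimates

By Lemma 2.2, $\partial_i\sigma=\sum_k\nabla^*\Phi^k$, with $\Phi^k$ supported in $\Lambda_{2^k}$ and $\|\Phi^k\|\lesssim e^{-c2^k}$. By Cauchy–Schwarz and (M1), the series
$$\gamma^i=\sum_kE\Big[\sum_b\xi_b\Phi_b^k\,\Big|\,\mathcal F_{\Lambda_{2^{k+1}}^c}\Big]$$
converges in $L^2$. It does not depend on $\ell$. Truncate it at scale $\ell_*$ and use (3.1). For $x\in\Lambda_{50\ell}$ and $g$ supported in $\Lambda_{100\ell}\setminus(x+\Lambda_{\ell_*})$, this gives
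$$\xi(g\,\partial_i\sigma_x)=E[g\gamma_x^i]+O(\ell^{-10}\|g\|).\tag{3.2}$$

**Lemma 3.3.** *For $1\le r\le\ell/4$ and $z,z'\in\Lambda_r$,*
$$\|E_{\mathbb H_r}\Delta_z\Delta_{z'}U\|+\|E_{\mathbb H_r}(\Delta_z-\Delta_{z'})U\|\lesssim r^2\omega.$$

*Proof. Step 1.* Let $W=\mathbb H_s$ with $|s|\le\ell/2$. Let $g$ be supported in the union of $W$ and a square of bounded side resting on $W$ at $(s,0)$. Assume that its conditional jets $J_0,J_1$ vanish. We claim that
$$|\xi(g)|\lesssim\omega\|g\|.\tag{3.3}$$
Take $s=0$ for simplicity. If the square has side $t$ and the conditional $J_2$ also vanishes, then $|\xi(g)|\lesssim t^2\|g\|$. This follows from the conditional Lemma 2.2, stopped at scale $\ell$, and (3.1).

Let $h$ be the conditional $J_2(g)$, so that $\|h\|\lesssim\|g\|$. Let $\alpha_t,\alpha'_t$ be uniform on the squares of side $t$ centred at $5te_1$ and $10te_1$. The functions $h\sigma(\alpha_t)\sigma(\alpha_t')$ have the same conditional jets as $g$ up to order two, and norm $O(t^{-2}\|h\|)$. Telescoping over dyadic $t$,
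$$\xi(g)=\xi\big(h\sigma(\alpha_{\ell_*})\sigma(\alpha'_{\ell_*})\big)+O(\|g\|\log\ell_*).$$

Write $\alpha'_{\ell_*}-\alpha'_\ell=\sum_i\partial_i^*\vartheta_i$, where $|\vartheta(x)|\lesssim1/|x|$ and $\vartheta$ is supported in the region swept out by the $\alpha_t'$. For $y$ in the support of $\alpha_{\ell_*}$, two translates of $h\sigma_y$ at distance more than $l_0$ are orthogonal: integrate first over the rightmost translate of $y$. Bessel's inequality gives $\sum_xE[h\sigma_y\gamma^i_x]^2\lesssim\|h\|^2$. So, by (3.2), replacing $\alpha'_{\ell_*}$ by $\alpha'_\ell$ costs $O(\|\vartheta\|_2\|h\|)=O(\omega\|h\|)$.

Next replace $\alpha_{\ell_*}$ by $\alpha_\ell$, using a similar field $\vartheta$. Since $\|h\sigma(\alpha'_\ell)\|\lesssim\|h\|/\ell$ and $\|\vartheta\|_1\lesssim\ell$, this costs $O(\|h\|)$. The resulting term is $O(\|h\|)$ by (3.1), which proves (3.3).

*Step 2.* We may assume $r\ge l_0$ and condition on $W=\mathbb H_{2r}$. Choose well separated sites $y,y'\notin W$ at bounded distance from $(2r,0)$. Let $\pi$ exchange $z$ with $y$ and $z'$ with $y'$. By (M3), $U$ is within $O(r^2)$ of a function $\tilde U$ that is symmetric in the sites of a square containing these four points.

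For $f\in L^2(\mathcal F_W)$, the change of variables $\pi$ has a bounded local density. It gives
$$E[f\Delta_z\Delta_{z'}U]=E[f'\Delta_y\Delta_{y'}U]+O(r^2\|f\|),$$
where $\|f'\|\lesssim\|f\|$ and $f'$ is supported in $W$ and near $y,y'$. After integrating out $\eta_y,\eta_{y'}$, we may assume that $f'$ does not depend on them. The main term is then $\xi(f'\sigma_y\sigma_{y'})$, to which (3.3) applies. The second bound follows from the identity $(\Delta_z-\Delta_{z'})\tilde U=(\eta_{z'}-\eta_z)\Delta_z\Delta_{z'}\tilde U$. ∎

**Lemma 3.4 (Hardy inequality).** *We have $\|E_{\mathbb H_0}\Delta_0U\|\le\ell\delta_\ell$, where $\sum_{\ell\text{ dyadic}}\delta_\ell^2<\infty$.*

*Proof.* Let $\mathsf e(r,r')$ be the sum of the norms of $(E_{\Lambda_{r'}}-E_{\Lambda_r})G$ over $G=\gamma^i$ and $G=\xi_{\{0,e_i\}}$, $i=1,2$. Orthogonality of martingale increments gives
$$\sum_{\ell\text{ dyadic}}\mathsf e(2^{-k}\ell,C\ell)^2\lesssim k+\log C.\tag{3.4}$$
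If $g$ is centred and supported in $x+(\Lambda_{r'}\setminus\Lambda_r)$, then (M1) gives $|E[g\gamma^i_x]|\lesssim(\mathsf e(r/2,r')+e^{-cr})\|g\|$.

By Lemma 3.3, we may replace $\Delta_0$ by $\Delta_y$ with $y=2\ell_*e_1$, at a cost $O(\ell_*^2\omega)$. We must then bound $\xi(h\sigma_y)$ for $h\in L^2(\mathcal F_{\mathbb H_0})$ with $\|h\|=1$. We may take $h$ centred, because $\xi(\sigma_y)=0$.

Move $y$ along the normal to distance $10\ell$, and then to the points of $a_\ell$, staying outside $\Lambda_{5\ell}$. By (3.2),
$$|\xi(h\sigma_y)-\xi(h\sigma(a_\ell))|\lesssim1+\ell\sum_{k\ge0}2^{-k}\mathsf e(2^{-k}\ell,20\ell).$$
After division by $\ell$, this is square summable by (3.4).

By our choice of extension, we may subtract $J_1(h)\sigma(a'_\ell)$ from $h$. It remains to show square summability of
$$\mathsf b_\ell=\sup\frac{|\xi(g\sigma(a_\ell))|}{\ell\|g\|},$$
the supremum being over $g\in\mathcal C_1$ supported in $\Lambda_\ell$. This sequence is bounded, by (3.1).

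Fix a large power $\kappa$ of $2$. Since $J_2(g\sigma(a_\ell))$ is exponentially small, we may use the extension of $\xi$ at scale $\kappa\ell$. Move $a_\ell$ to $a_{\kappa\ell}$ as above. Then write $g=\nabla^*\Phi+g'$ in $\Lambda_{\kappa\ell}$, with $\|g'\|\lesssim\kappa^{-2}\|g\|$. The function $\Phi_b\sigma(a_{\kappa\ell})$ has norm $O(\|\Phi_b\|/\kappa\ell)$, and it is orthogonal to all functions of the sites within distance $\kappa\ell$ of $b$. Hence
$$\mathsf b_\ell\le C\kappa^{-1}\mathsf b_{\kappa\ell}+C_\kappa\big(\mathsf e(\ell,20\kappa\ell)+\ell^{-1}\big),$$
with $C$ independent of $\kappa$. Choose $\kappa>2C$, iterate, and use (3.4). ∎

### 3.3 Local equilibrium at the boundary

Let $N=\sum_xu_x$. The sum is formal, but $N_A=E_AN$ is well defined for finite $A$. Put $\mathsf r=\omega\ell\delta_\ell+\omega^2$.

**Lemma 3.5.** *Let $A\subset\mathbb H_0\cap\Lambda_{\ell/2}$ and $r\ge1$. Put $A^\circ=A\setminus\Lambda_r$ and $h^\circ=E_{A^\circ}\Delta_0U$. For $A^\circ\subset A'\subset A\cup\Lambda_r$ and $y\in\Lambda_r$,*
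$$\|E_{A'}\Delta_yU-h^\circ\|+\|E_{A'}U-E_{A^\circ}U-h^\circ(N_{A'}-N_{A^\circ})\|\lesssim r^C\omega.\tag{3.5}$$
*Suppose that $|f|\le1$, and that for all $s\ge r$ the function $f$ is within $Ce^{-c(s-r)}$ of a function supported in $\Lambda_s$. Then*
$$E[(h^\circ)^2f]=\|E_A\Delta_0U\|^2\,Ef+O(r^C\mathsf r).\tag{3.6}$$

*Proof.* We first show that, for any $G$ and $z\notin A'$,
$$\|E_{A'\cup\{z\}}G-E_{A'}G\|\lesssim\sum_se^{-cs}\max_{y\in(z+\Lambda_s)\setminus A'}\|E_{A'\cup(z+\Lambda_s)}\Delta_yG\|.\tag{3.7}$$
The left side is comparable to $\|\mathrm{Cov}(G,\eta_z|\mathcal F_{A'})\|$. Expand $\eta_z-E_{A'}\eta_z$ by integrating successively over the sets $V_s=(z+\Lambda_s)\setminus A'$. By (M1), the $s$-th increment is $O(e^{-cs})$. It is centred given the outside of $V_s$. By (M2) it equals $\sum_{y\in V_s}\sigma_y\Psi_y$, where $\Psi_y$ is supported in $z+\Lambda_{s+l_0}$, does not depend on $\eta_y$, and has conditional $L^2$ norm $O(e^{-cs})$. This gives (3.7).

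Add the sites of $A'\setminus A^\circ$ one at a time. With $G=\Delta_0U$, (3.7) and Lemma 3.3 bound the first term of (3.5). For radii above $\ell/4$ we use $\|U\|\lesssim\ell^2$ instead of Lemma 3.3. With $G=U-h^\circ N$, we have $\Delta_yG=\Delta_yU-h^\circ$ for $y\notin A^\circ$. So the bound on the first term, at radii $r+s$, gives the bound on the second.

For (3.6), expand $f-Ef$ by integrating successively over the $\Lambda_s$. The $s$-th increment is orthogonal to $(E_{A\setminus\Lambda_s}\Delta_0U)^2$, and it decays exponentially for $s\ge Cr$. By (3.5) and Lemma 3.4, that square differs from $(h^\circ)^2$ by $O((r+s)^C\mathsf r)$ in $L^1$. ∎

### 3.4 Proof of Proposition 3.2

Let $A$ be a rectangle centred near the origin, with sides $n_1,n_2\in[\ell/16,\ell/8+1]$. Call a bond a *boundary bond* if it lies within a large fixed distance of the boundary of $A$. Call the other bonds in $A$ *bulk bonds*. Set
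$$\mathcal B_b(G)=E[(G-E_AG)\,c_b\nabla_bE_AG]-\tfrac12\mathbf 1_{b\text{ boundary}}\,E[c_b(\nabla_bE_AG)^2].$$
Since $\xi(LU_A)=0$ and $\nu$ is invariant,
$$\tfrac12\sum_{b\text{ bulk}}E[c_b(\nabla_bU_A)^2]=\sum_b\mathcal B_b(U)+O(e^{-c\ell}).\tag{3.8}$$
The left side is at least $c\ell^2(\|\xi\|^2-o(1))$. We show that, on average over $n_1$ and $n_2$, the right side is
$$O(\mathsf{err}),\qquad\mathsf{err}:=\ell\,\mathsf r+\ell^2\delta_\ell^2.$$

Assign to each bond a nearest site $x$ in the layers just outside the four faces, covariantly along each face. Expand $c_b$ into pieces supported in $x+\Lambda_r$, of size $O(e^{-cr})$. For a boundary bond, apply (3.5) and (3.6) to each piece. Since $h^\circ$ and $E_{A^\circ}U$ do not depend on the sites of $b$, we obtain
$$\mathcal B_b(U)=\|E_A\Delta_xU\|^2\,\mathcal B_b(N)+O(\mathsf r).$$
For a bulk bond at depth $t$, only pieces of radius at least $t/2$ around $b$ contribute, and $\|\nabla_bU_A\|\lesssim1$ by (M3). So (3.5) gives $\mathcal B_b(U)=O(e^{-ct}\mathsf r)$.

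By (M1), $\mathcal B_b(N)$ approaches its half-plane value exponentially fast away from the corners. Therefore
$$\sum_b\mathcal B_b(U)=\sum_{i=1}^4\lambda_i\mathsf H_i(A)+O(\mathsf{err}),\qquad\mathsf H_i(A)=\sum_{x\in\text{layer }i}\|E_A\Delta_xU\|^2,$$
where the constants $\lambda_i$ depend only on the model. Faces $1,2$ are the vertical ones.

Now apply the identity (3.8) to $N$ in place of $U$. We have $E[N\,LN_A]=\partial_\theta\nu_\theta(LN_A)=0$, and $\nabla_bN_A=0$ on bulk bonds. Thus
$$(\lambda_1+\lambda_2)n_2+(\lambda_3+\lambda_4)n_1=O(1)$$
for all rectangles. Hence $\lambda_1=-\lambda_2$ and $\lambda_3=-\lambda_4$.

It remains to compare opposite faces. Add layer $i\in\{1,2\}$ to $A$ one site at a time. Let $A_x$ be the set reached just before $x$, and let $A^+$ be the final rectangle. By Lemma 3.5,
$$\|U_{A^+}\|^2-\|U_A\|^2=\chi\sum_x\|E_{A_x}\Delta_xU\|^2+O(\mathsf{err}).$$
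Here we used that $\|N_{A_x\cup\{x\}}-N_{A_x}\|^2$ converges exponentially fast away from the corners. Its limit is $\chi$, because $\|N_A\|^2\sim\chi|A|$.

Since $A\subset A_x\subset A^+$, Lemma 3.3 places the last sum between $\mathsf H_i(A)$ and $\mathsf H_i(A^+)+O(\mathsf{err})$. By translation covariance, the left side is the same for $i=1$ and $i=2$, and $\mathsf H_i$ depends only on the side lengths. So, with $n_2$ fixed,
$$\mathsf H_1(n_1)\le\mathsf H_2(n_1+1)+O(\mathsf{err}),\qquad\mathsf H_2(n_1)\le\mathsf H_1(n_1+1)+O(\mathsf{err}).$$
As $\mathsf H_i\lesssim\ell^3\delta_\ell^2$, the average of $\mathsf H_1-\mathsf H_2$ over $n_1$ is $O(\mathsf{err})$. The same holds for $\mathsf H_3-\mathsf H_4$. We conclude that
$$\|\xi\|^2\lesssim\delta_\ell\sqrt{\log\ell}+o(1).$$
Along $\ell=2^k$, square summability of $\delta_{2^k}$ gives $\liminf_k\sqrt k\,\delta_{2^k}=0$. Hence $\xi=0$. ∎

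## 4 The superdiffusive fluctuation–dissipation relation

Set $T=\log\tau$, $K=\exp((\log T)^3)$, $S=S_\tau$, and
$$|||F|||=\inf\{[\Phi]+\sqrt\tau\,[g]:F=\nabla^*\Phi+g\}.$$

**Proposition 4.1.** *There is a positive definite matrix $D^{\lim}$, of the form stated in Theorem 1.1 if $j''(\rho)\ne0$, and there are $Q$ and $D$ depending on $\tau$, such that as $\tau\to\infty$:*

*(a) $S^{-1}DS^{-1}$ converges to a matrix with symmetric part $D^{\lim}$, and $S^{-1}\mathsf GS^{-1}\to\chi D^{\lim}$;*

*(b) $Q$ is centred and supported in $\Lambda_{\sqrt\tau/K^2}$, and $\|Q\|_T+\sum_b\|\nabla_bQ\|_4\le K^{1/4}$;*

*(c) $R=F+\sum_i\partial_iF_i$, with $|||S^{-1}F|||\to0$ and $|||F_i|||\le\sqrt\tau/K$.*

It suffices to prove this with errors $O(\varepsilon)+o(1)$ for each fixed $\varepsilon>0$, and then let $\varepsilon\to0$ slowly. We assume $j''(\rho)\neq0$ until the end of Section 4.4, and set $\beta=|j''(\rho)|/2$.

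Apply Theorem 3.1 to $\mathfrak f\cdot w\in\mathcal C_2$. This gives $d$, a corrector $Q^\perp$ and a residual $R^\perp$. Put $D_\perp=\mathfrak f\cdot d$. Lemma 2.3 and (2.3) give $|\mathsf G[\mathfrak f]-\chi D_\perp|\lesssim\varepsilon\,\mathsf G[\mathfrak f]^{1/2}$ and $\mathsf G[\mathfrak f]\ge c$. Hence $D_\perp>0$.

### 4.1 Scales, kernels and remainders

Fix a large constant $\kappa$, and set $h=\lceil3\log K/\log\kappa\rceil$ and $r_m=K^{100}\kappa^m$. Let $M$ be the largest $m$ with $r_m\le\sqrt\tau/K^3$.

Let $D_m$ be the symmetric matrix with $D_m\mathfrak f=d$ and $\mathfrak e\cdot D_m\mathfrak e=\Upsilon_m$. Here $\Upsilon_m=\log K$ for $m\le0$, and
$$\dot\Upsilon_m:=\Upsilon_{m+1}-\Upsilon_m=\frac{4\beta^2\chi\log\kappa}{2\pi\sqrt{\det D_{m-h}}}\qquad(m\ge0).\tag{4.1}$$
We have $\det D_m=D_\perp\Upsilon_m+O(1)$, and $\Upsilon_{m+1}/\Upsilon_{m-h}\to1$ uniformly in $m$. Summing the increments of $\Upsilon_m^{3/2}$ and using $M\log\kappa\sim T/2$, we find
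$$\Upsilon_M\sim d^{\lim}T^{2/3}.\tag{4.2}$$

Put $|z|_m^2=z\cdot D_{m-h}^{-1}z$. Let $\mathsf s$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
$$q_m(z)=\frac1{2\pi\sqrt{\det D_{m-h}}}\int_{|z|_m}^\infty\big(\mathsf s(t/r_m)-\mathsf s(t/r_{m+1})\big)\frac{dt}t,\qquad\psi_{m,r}(z)=\frac{\mathsf s'(|z|_m/r)}{2\pi\sqrt{\det D_{m-h}}\;r|z|_m}.$$
The $\psi_{m,r}$ are probability densities, and $q_m$ is constant on $\{|z|_m\le r_m\}$. Polar coordinates give
$$-\nabla\cdot D_{m-h}\nabla q_m=\psi_{m,r_m}-\psi_{m,r_{m+1}},\qquad\int\nabla q_m\nabla q_m^T\le\tfrac12q_m(0)D_{m-h}^{-1}.\tag{4.3}$$
By (4.1), $\dot\Upsilon_m=4\beta^2\chi q_m(0)$.

Let $k_m=\partial^*q_m$. Let $a_m$ be a smooth lattice probability kernel supported in $\{|y|_m\le r_m/2\}$, obtained by rescaling a fixed bump. The quadratic remainder at level $m$ is
$$\Theta_m=a_m*\big(u\cdot u(\psi_{m,r_m})\big).$$

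We shall perform $n=O(\log T)$ iterations, each of which amplifies errors by at most $\tau^C$. We call *tiny* any error of size $\tau^{O(\log T)}e^{-cK}$, and we omit such errors. Thus functions whose supports are at distance $K$ are treated as independent. We also truncate the rates at range $K$, which changes $w$ and $\mathcal LQ$ by tiny quasi-local functions.

Call $F$ *flat* if $J_0(F)$ and $J_1(F)$ are tiny, and put
$$\langle\!\langle F\rangle\!\rangle_r=\inf\{|\Phi|_1+r^2\|g\|:F=\nabla^*\Phi+g,\text{ with $\Phi,g$ supported in }\Lambda_r\}.$$
For flat $F$, Lemma 2.2 shows that increasing $r$, up to $\tau$, costs at most a factor $CT$. In particular $\langle\!\langle w\rangle\!\rangle_r\lesssim T$ for $r\ge CK$. If $F$ is flat, $r\ge K$, and $G$ is centred and supported in $\Lambda_{r'}\setminus\Lambda_{3r}$, then $FG$ is flat and
$$\langle\!\langle FG\rangle\!\rangle_{r'}\lesssim(r'/r)^2\,\langle\!\langle F\rangle\!\rangle_r\,\|G\|.\tag{4.4}$$

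Let $\mathsf T_n=T^{C_*(n+1)}$. At iteration $n$, a *remainder of level $m$* is a function $\mathcal E^0+\sum_i\partial_i\mathcal E^i$, where the $\mathcal E$'s are flat and
$$\langle\!\langle\mathcal E^0\rangle\!\rangle_{Kr_m}\le\mathsf T_n/K,\qquad\langle\!\langle\mathcal E^i\rangle\!\rangle_{Kr_m}\le\mathsf T_nr_m.$$
We write $\equiv$ for equality up to a remainder. One iteration loses at most a factor $T^C$ in these bounds, with $C$ independent of $n$ and $C_*$. So a large $C_*$ can be fixed once and for all.

Write $\langle A;F,G\rangle=\sum_{y,z}A(y,z)F_yG_z$.

**Lemma 4.2.** *Let $r=r_m$. Let $A$ be supported in $\Lambda_{Tr}^2$, vanish for $|y-z|\le r/C$, and satisfy $|A|\le\lambda r^{-2}$. Let $F,G$ be centred and supported in $\Lambda_{r/K}$. Then $\langle A;F,G\rangle$ is flat, and its norm $\langle\!\langle\cdot\rangle\!\rangle_{Kr}$ is at most:*

*(i) $T^C\lambda r\,\langle\!\langle F\rangle\!\rangle_{r/K}[G]$, if $F$ is flat;*

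*(ii) $T^C\lambda r^2[F][G]$.*

*(iii) If $\sum_xA(x+y,x+z)=0$ for all $y,z$, then $\langle A;F,G\rangle=\sum_i\partial_i\langle A_i;F,G\rangle$, where the $A_i$ are as above with $\lambda$ replaced by $T^Cr\lambda$.*

*Proof.* For (i), apply (4.4) to $F_y\,G(A(y,\cdot))$ and sum over $y$. For (ii), cut $\Lambda_{Tr}$ into $T^C$ squares of side $r/C'$. On each pair of squares the two factors are independent, so $\|\langle A;F,G\rangle\|\le T^C[F][G]\|A\|_2$. For (iii), take discrete primitives in $y$ at fixed $z-y$. ∎

**Lemma 4.3.** *Let $V$ be a kernel in two or three variables, supported on points of $\Lambda_\tau$ at mutual distance at least $10K$. Then $\|\sum V(z)u_{z_0}u_{z_1}\cdots\|\lesssim\|V\|_2$, and*
$$\sum_zV(z)\,(\partial_iu)_{z_0}u_{z_1}\cdots=\nabla^*\Phi,\qquad\|\Phi\|\lesssim\|V\|_2,$$
*where $\Phi$ is linear and translation covariant in $V$.*

*Proof.* In the second moment, only pairings between the two copies contribute, which gives the first bound. By Lemma 2.2, up to a tiny error, $\partial_iu$ is the divergence of a flow of range $K$ with bounded $|\cdot|_1$ norm. Multiply it by the other factors, and use the first bound and Young's inequality. ∎

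The transverse residual satisfies, at every level $m\ge-h$,
$$R^\perp\equiv\nabla^*\Phi^\perp,\qquad[\Phi^\perp]\le2\varepsilon.\tag{4.5}$$
Indeed, take $\Phi^\perp=a*\Phi^K$, with $\Phi^K$ from Theorem 3.1 and $a$ a smooth probability kernel of width $K^{10}$. Then $[\Phi^\perp]\le\|\bar\Phi^K\|+CK|\Phi^K|_1\|\partial a\|_1$. The difference $\nabla^*\Phi^K-\nabla^*\Phi^\perp$ has the form $\sum_i\partial_i\mathcal E^i$ with $\langle\!\langle\mathcal E^i\rangle\!\rangle\lesssim C_\varepsilon K^{10}$, and $\langle\!\langle g^K\rangle\!\rangle\lesssim C_\varepsilon T/K$.

### 4.2 The two-scale expansion

**Proposition 4.4.** *For $0\le n\le\lceil100\log T\rceil$ and $-h\le m\le M$, there are a centred $Q_m$ supported in $\Lambda_{Tr_m}$ and a flow $\Phi_m$ supported in $\Lambda_{Kr_m}$ such that*
$$R_m:=\mathfrak e\cdot w+\tfrac12\mathfrak e\cdot D_m\partial u+\mathcal LQ_m\equiv\beta\Theta_m+\nabla^*\Phi_m,\tag{4.6}$$
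$$[\Phi_m]\le\big(0.9^nT^2+(\log K)^2\big)\Upsilon_m^{3/8}+C_1\varepsilon\,\Upsilon_m^{1/2},\tag{4.7}$$
$$\|Q_m\|_p\le\mathsf T_n\,p^{n+1}\quad(p\ge2),\qquad\sum_b\|\nabla_bQ_m\|_4\le\mathsf T_n.\tag{4.8}$$

If $n=0$ or $m\le0$, we take $Q_m=0$. Apply Lemma 2.2 to $\mathfrak e\cdot w$ at the scale $\ell=C\sqrt{\Upsilon_m}\,r_m$ of the support of $\Theta_m$. It leaves a function $g$ such that $g-\beta\Theta_m$ is flat, with $J_2=O(T^C/r_m)$ and $\ell^2\|g-\beta\Theta_m\|\lesssim\sqrt{\Upsilon_m}$. Correct $J_2$ by a small multiple of $\Theta_m$, and use the $\mathcal C_2$ case of Lemma 2.2 to pass to the scale $Kr_m$. This gives (4.6) with $[\Phi_m]\lesssim\log r_m+\Upsilon_m$. This bound is $O(T)$ in general, and $O(\log K)$ for $m\le0$.

Suppose now that the proposition holds for $n$. Put $\mathbf Q_m=\mathfrak eQ_m+\mathfrak fQ^\perp$, and define $\mathbf R_m$ and $\mathbf\Phi_m$ in the same way. For $m\ge0$, let $P_m$ be the centred version of
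$$a_m*\big(u\cdot u(q_m)+2\,\mathbf Q_{m-h}\cdot u(k_m)\big).$$
The correctors at iteration $n+1$ are $Q^{\rm new}_m=\beta\sum_{0\le m'<m}P_{m'}$.

**Lemma 4.5.** *We have*
$$\mathcal LP_m\equiv2a_m*\big(\mathbf R_{m-h}\cdot u(k_m)\big)+a_m*\big(u\cdot u(\psi_{m,r_{m+1}})\big)-\Theta_m-2\beta\chi q_m(0)\,\mathfrak e\cdot\partial u.$$

*Proof.* We drop the index $m$. Put
$$A(y,z)=\tfrac12(a(y)+a(z))\,q(z-y),\qquad A^i(y,z)=a(y)k^i(z-y).$$
Up to a constant, $P=\langle A;u,u\rangle+2\sum_i\langle A^i;\mathbf Q^i,u\rangle$.

The operator $L$ obeys the Leibniz rule exactly on both terms. For the first, this is because $A$ is additive in $(y,z)$ near the diagonal. For the second, the supports are separated. The Leibniz defect of $\mathcal L-L$ has kernels $(1-\text{shift})\,\partial_i^y\partial_i^zA$ and $(1-\text{shift})\,\partial_i^y\partial_i^zA^{i'}$, where the shift acts on both variables. These vanish near the diagonal and are $O(r^{-5})$, so they give remainders by Lemma 4.2(ii).

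The first term therefore produces $2\sum_i\langle\partial_i^yA;w^i,u\rangle$, where
$$2\partial_i^yA=2A^i+(a(z)-a(y))\,k^i(z-y)+\partial_ia(y)\,q(z-y-e_i).$$
The middle kernel gives a remainder, by Lemma 4.2(iii) and (i). The last one gives $a*\partial_i^*F^i$, where $F^i=w^i\cdot u(q(\cdot-e_i))$. Since $q$ is constant near the origin,
$$J_1(F^i)=q(0)\,\partial_\theta^2\nu_\theta(w^i)|_{\theta=0}=2\beta\chi^2q(0)\,\mathfrak e_i.$$
Split $q$ into its part on $\Lambda_{10K}$ and dyadic annuli, and apply (4.4) to each annulus. This shows that the flat function $F^i-J_0(F^i)-J_1(F^i)u/\chi$ has norm $\langle\!\langle\cdot\rangle\!\rangle\le T^Cr$. Also $a*\partial_i^*u\equiv-\partial_iu$. Hence
$$\mathcal L\langle A;u,u\rangle\equiv2\sum_i\langle A^i;w^i,u\rangle-2\beta\chi q(0)\,\mathfrak e\cdot\partial u.$$

In the second term, when $\mathcal L$ acts on $u$ we get the terms $\langle\partial^z_{i'}A^i;\mathbf Q^i,w^{i'}\rangle$. These are remainders by Lemma 4.2(i) with $F=w^{i'}$, because $[\mathbf Q_{m-h}]\le T^C\mathsf T_nr/K^3$.

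When $\mathcal L$ acts on $\mathbf Q$, we substitute $\mathcal L\mathbf Q=\mathbf R-w-\frac12D_{m-h}\partial u$. The terms in $w$ cancel. In the term in $D_{m-h}$, sum by parts in $y$. If the difference falls on $a$, we get a remainder by Lemma 4.2(iii) and (ii). If it falls on $k$, we get $a*(u\cdot u(\nabla\cdot D_{m-h}\nabla q))$, up to a kernel of size $T^Cr^{-5}$. Now use (4.3). ∎

Insert (4.5) and (4.6) for $\mathbf R_{m-h}$ into the lemma. A remainder of level $m-h$, multiplied by $u(k_m)$ and averaged with $a_m$, is a remainder of level $m$. For $\mathcal E^0$ this is Lemma 4.2(i) with $\lambda\asymp1/r_m$. For $\partial_i\mathcal E^i$, sum by parts and use it with $\lambda\asymp r_m^{-2}$.

Since $\frac12\dot\Upsilon_m=2\beta^2\chi q_m(0)$, the terms in $\mathfrak e\cdot\partial u$ cancel, and
$$R^{\rm new}_m\equiv\beta\Theta_m+\nabla^*\Phi_0+\beta\sum_{0\le m'<m}(\mathrm I_{m'}+\mathrm{II}_{m'}+\mathrm{III}_{m'}),\tag{4.9}$$
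where
$$\mathrm I_m=2\nabla^*\big(a_m*(\mathbf\Phi_{m-h}\cdot u(k_m))\big),\qquad\mathrm{II}_m=2\beta\,a_m*\big(\Theta_{m-h}\,u(\mathfrak e\cdot k_m)\big),$$
$$\mathrm{III}_m=a_m*\big(u\cdot u(\psi_{m,r_{m+1}}-\psi_{m+1,r_{m+1}})\big).$$
In $\mathrm{III}_m$ we replaced $a_{m+1}$ by $a_m$, using Lemma 4.2(iii) and (ii).

### 4.3 The contraction

We now write each sum in (4.9) as a divergence and estimate its flow. In the first two cases we replace continuum divergences by lattice ones. By the first bound of Lemma 4.3, the resulting errors are flat, with $\langle\!\langle\cdot\rangle\!\rangle\le T^Cr_m/r_{m-h}^2\le1/K$.

*The terms III.* Along $D_s=D+s\,\mathfrak e\mathfrak e^T$, the corresponding densities satisfy
$$\partial_s\psi=-\mathrm{div}\big(\tfrac12\mathfrak e\,(\mathfrak e\cdot D_s^{-1}z)\,\psi\big).$$
So the difference of densities in $\mathrm{III}_m$ is the divergence of a field supported away from the origin, with $\ell^2$ norm $O(\Upsilon_m^{-3/4}(\Upsilon_{m+1-h}-\Upsilon_{m-h}))$. By Lemma 4.3 and the triangle inequality, the sum has a flow with $[\,\cdot\,]\lesssim\Upsilon_m^{1/4}$.

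*The terms II.* Let $\tilde\psi=\psi_{m-h,r_{m-1}}$. As in (4.3),
$$\psi_{m-h,r_{m-h}}-\tilde\psi=\mathrm{div}\,\vartheta,\qquad\|\vartheta\|_2^2\lesssim\Upsilon_m^{1/2}\log K.$$
Moreover $\mathfrak e\cdot\nabla q_m=\mathrm{div}\,\vartheta'$, where
$$\vartheta'=(\mathfrak f\cdot z)\big((\mathfrak e\cdot\nabla q_m)\mathfrak f-(\mathfrak f\cdot\nabla q_m)\mathfrak e\big).$$
This field is supported in the same annulus as $\nabla q_m$, and $\|\vartheta'\|_2^2\lesssim r_m^2\dot\Upsilon_m$.

Thus $\mathrm{II}_m$ is a sum of two expressions covered by Lemma 4.3. Their kernels are probability averages of shifts of $\vartheta\otimes(\mathfrak e\cdot k_m)$ and $\tilde\psi\otimes\vartheta'$. We have $\|\tilde\psi\|_2^2\lesssim\Upsilon_m^{-1/2}r_m^{-2}$ and, by (4.3), $\|\mathfrak e\cdot k_m\|_2^2\lesssim\dot\Upsilon_m/\Upsilon_m$. So both kernels have squared norm $O(\Upsilon_m^{-1/2}\dot\Upsilon_m\log K)$. The annuli have bounded overlap in $m$, so the squared norms add up to a constant factor. The sum has a flow with $[\,\cdot\,]\lesssim\Upsilon_m^{1/4}\sqrt{\log K}$.

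*The terms I.* Here the constant matters. Split $k_m=k'_m+k_m''$, with $k_m'(z)=k_m(z)\,\mathsf s(|z|_m/4r_m)$. Within each of the two families, the flows from different levels are orthogonal. Indeed, at a given bond, the centred factor $u_z$ of the higher level is far from all the other factors.

Test one level against $f$. The flow becomes $\sum_zu_z\Psi^z$, with
$$\Psi^z=\sum_i\mathbf\Phi^i_{m-h}\big((a_m*f)\,k'^{\,i}_m(z-\cdot)\big).$$
At each bond, the factors $u_z$ are independent of the $\Psi^z$. The spectral density of $u$ is at most $\chi+C|p|^2$. Hence the squared norm is at most
$$\chi\sum_z\|\Psi^z\|^2+C\sum_z\|\partial_z\Psi^z\|^2.$$
The second sum is $O(T^Cr_m^{-2}\|f\|_2^2)$. The first satisfies
$$\sum_z\|\Psi^z\|^2\le\big([\Phi_{m-h}]\,\|\mathfrak e\cdot k_m\|_2+2\varepsilon\|\mathfrak f\cdot k_m\|_2\big)^2\|f\|_2^2.$$
By (4.3),
$$4\beta^2\chi\|\mathfrak e\cdot k_m\|_2^2\le(1+o(1))\frac{\dot\Upsilon_m}{2\Upsilon_m},\qquad\|\mathfrak f\cdot k_m\|_2^2\lesssim\dot\Upsilon_m.$$
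For $k_m''$ the same bounds hold with an extra factor $\log8/\log\kappa$.

Collecting the three estimates,
$$[\Phi_m^{\rm new}]\le\Big(1+\sqrt{\tfrac{\log8}{\log\kappa}}+o(1)\Big)\Big(\sum_{0\le m'<m}[\Phi_{m'-h}]^2\frac{\dot\Upsilon_{m'}}{2\Upsilon_{m'}}\Big)^{1/2}+C\varepsilon\Upsilon_m^{1/2}+C\,\Upsilon_m^{1/4}\log K.$$
For $\alpha\in\{3/4,1\}$,
$$\sum_{m'<m}\Upsilon_{m'}^\alpha\frac{\dot\Upsilon_{m'}}{2\Upsilon_{m'}}\le(1+o(1))\frac{\Upsilon_m^\alpha}{2\alpha}.$$
Since $\sqrt{2/3}<0.9$, Minkowski's inequality gives (4.7) for $n+1$, once $\kappa$ and then $C_1$ are large enough.

It remains to check (4.8). Expand the smooth kernel $A$ in a Fourier series on a cube of side $CTr_m$ and use (2.1). This gives $\|\langle A;u,u\rangle\|_p\le T^Cp$. By independence, the other part of $P_m$ has $L^p$ norm at most $T^C\sqrt p\,\|\mathbf Q_{m-h}\|_p$.

The operator $\nabla_b$ obeys the Leibniz rule on $P_m$. When it acts on $\mathbf Q_{m-h}$, the sum over $b$ of the $L^4$ norms is at most $T^C\mathsf T_n$, by independence. When it acts on $u$, it produces a difference of the kernel. By (2.1), each of the $T^Cr_m^2$ relevant bonds then contributes at most $T^C\mathsf T_nr_m^{-2}$. This completes the proof of Proposition 4.4. ∎

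### 4.4 Proof of Proposition 4.1

Take $n=\lceil100\log T\rceil$, $Q=\mathbf Q_M$ and $D=D_M$. Then (b) follows from (4.8), and the first part of (a) from (4.2). By (4.7), $[\Phi_M]\le(C\varepsilon+o(1))T^{1/3}$.

As for the terms II, we may replace $\psi_{M,r_M}$ by $\psi_{M,\sqrt\tau}$ in $\Theta_M$. This costs a flow with $[\,\cdot\,]\lesssim\Upsilon_M^{1/4}\sqrt{\log K}=o(T^{1/3})$. What is left, including the lattice error, is a quadratic form $g$ in separated points, with $[g]\lesssim\tau^{-1/2}$.

For flat $\mathcal E$, Lemma 2.2 and (2.1) give $|||\mathcal E|||\lesssim T\langle\!\langle\mathcal E\rangle\!\rangle_{Kr_M}$. Together with (4.5), this proves (c).

Finally, we apply Lemma 2.3 with $|S\zeta|=1$, and note that $[Q]\le Kr_M$.

* By (2.3), the flows contribute $(C\varepsilon+o(1))\,\mathsf G[\zeta]^{1/2}$.
* The form $g$ contributes at most $[Q][g]=o(1)$, since its covariance with each $u_x$ is tiny.
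* The terms $\mathcal E^0$ contribute $O(\mathsf T_n/K)(1+\mathsf G[\zeta]^{1/2})$.
* The terms $\langle X_\zeta,\partial_i\mathcal E^i\rangle=\zeta_iJ_1(\mathcal E^i)$ are tiny.

This proves the second part of (a).

If $j''(\rho)=0$, both components of $w$ lie in $\mathcal C_2$. Theorem 3.1 provides both rows of $D$ and a fixed local $Q$. The argument for (4.5) then gives (c), and Lemma 2.3 gives (a) and positive definiteness. ∎

## 5 The invariance principle

*Proof of Theorem 1.2.* Fix $t_0>0$ and $\varphi\in\mathcal S(\mathbb R^2)$, and let
$$\varphi_t(x)=(\det\Sigma_\tau)^{-1/2}\varphi(\Sigma_\tau^{-1}(x-tv)).$$
Then $\|S\partial\varphi_t\|_2\lesssim\tau^{-1/2}$ and $\|\partial^2\varphi_t\|_2\lesssim\tau^{-1}$. Let $\mathcal M$ be the Dynkin martingale of $Z(\varphi_t)(\eta_t)$, with the corrector of Proposition 4.1.

*The drift.* By Taylor's formula, $(\partial_t+L)Z(\varphi_t)=\mathcal LZ(\varphi_t)+O(\tau^{-3/2})$ in $L^2$. The forward–backward martingale inequality [KLO12, CLO01] states that
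$$E\sup_{s\le t}\Big|\int_0^s\nabla^*\Phi_{s'}(\eta_{s'})\,ds'\Big|^2\lesssim\int_0^t\|\Phi_s\|^2ds.$$
Therefore
$$E\sup_{t\le\tau t_0}\Big|\int_0^tF(f_s)(\eta_s)\,ds\Big|^2\lesssim\tau\,|||F|||^2\sup_s\|f_s\|_2^2.\tag{5.1}$$
By (c), the time integral of $R(\partial\varphi_s)$ tends to zero uniformly. By (a), $\tau\Delta_D\varphi_t$ differs from $(\nabla\cdot D^{\lim}\nabla\varphi)_t$ by $o(1)$ in $\ell^2$.

*The corrector.* Take $p=T$. By (b) and (2.1), $\|Q(\partial\varphi_t)\|_p\lesssim1/K$, and the same holds for its time derivative.

Suppose first that $\varphi$ is supported in a unit ball. Bound $\sup_t|Q(\partial\varphi_t)(\eta_t)|^p$ by its initial value, its values at the relevant jump times, and the integral of its time derivative. At most $\tau^C$ bonds are involved, and each exchange has a bounded density with respect to $\nu$. So the expectation is at most $\tau^C(C/K)^p$. As $\tau^{1/p}=e$,
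$$\Big\|\sup_{t\le\tau t_0}|Q(\partial\varphi_t)(\eta_t)|\Big\|_p\lesssim1/K.$$
A partition of unity extends this to all $\varphi\in\mathcal S$. In particular, the largest jump of $\mathcal M$ tends to zero in $L^2$.

*The quadratic variation.* Its rate is $\Gamma_t=\sum_bc_b(\nabla_bZ(\varphi_t))^2$. Let $\ell=\sqrt\tau/K^2$. By (b), replacing $\nabla_bZ(\varphi_t)$ by $\nabla_bX_{\nabla\varphi_t(b)}$ makes errors whose squared norms sum to $O(K^{1/2}\ell^2\tau^{-2})=o(1/\tau)$. So, by (a),
$$\tau E\Gamma_t\to\chi\int\nabla\varphi\cdot D^{\lim}\nabla\varphi.$$
By (M1) and the $L^4$ bound in (b), $\mathrm{Var}(\tau\Gamma_t)\lesssim K\ell^2/\tau\to0$.

The martingale invariance principle [EK86, Theorem 7.1.4] now applies. We obtain
$$Y_t^\tau(\varphi)=Y_0^\tau(\varphi)+\tfrac12\int_0^tY_s^\tau(\nabla\cdot D^{\lim}\nabla\varphi)\,ds+\chi^{-1/2}\mathcal M_{\tau t}+o(1),$$
uniformly on $[0,t_0]$ in probability. The martingale is bounded in $L^2$ and converges to a Brownian motion of variance $\int\nabla\varphi\cdot D^{\lim}\nabla\varphi$. The integral term is tight by stationarity, and $Y_0^\tau$ converges to white noise by (M1).

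Mitoma's criterion [Mit83] gives tightness of $Y^\tau$. Every limit point is continuous and solves the Ornstein–Uhlenbeck martingale problem, whose solution is unique [HS78]. ∎

## 6 The sharp asymptotics of the diffusivity

*Proof of Theorem 1.1.* Fix $\tau$, take $\varphi\in C_c^\infty(\mathbb R^2)$, and set
$$\varphi^\delta_t(x)=(\det S)^{-1/2}\varphi(\delta S^{-1}(x-tv)).$$
At fixed times the two-point function decays faster than any power of $|x|$, and its total mass is $\chi$. Expanding the autocorrelation of $\varphi^\delta$ to second order gives
$$\lim_{\delta\to0}E\big(u(\varphi_\tau^\delta)(\eta_\tau)-u(\varphi_0^\delta)(\eta_0)\big)^2=\int\nabla\varphi\cdot S^{-1}\big(\chi\tau D(\tau)-C_0\big)S^{-1}\nabla\varphi,$$
where $C_0=\sum_xxx^T\mathrm{Cov}_\nu(\eta_x,\eta_0)$.

Now decompose the same increment by Dynkin's formula for $Z(\varphi^\delta_t)$. As $\delta\to0$, the variance of the martingale tends to $\tau\int\nabla\varphi\cdot S^{-1}\mathsf GS^{-1}\nabla\varphi$. All terms containing two or more derivatives of $\varphi^\delta$ vanish. The boundary terms have norm $O([Q])=o(\sqrt\tau)$. By (5.1) and (c), the integral of $F(\partial\varphi^\delta_s)$ also has norm $o(\sqrt\tau)$.

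Divide by $\chi\tau$ and use (a). Since the matrices $\int\nabla\varphi\nabla\varphi^T$ span the symmetric matrices, $S_\tau^{-1}D(\tau)S_\tau^{-1}\to D^{\lim}$. ∎

## Appendix A Estimates in the canonical ensemble

### A.1 Proof of Lemma 2.1

Fix the configuration on $W$, and write $\nu_\theta$ for the conditional measure. Let $h_\theta$ be the density of $\nu_\theta$ with respect to $\nu$ on $\mathcal F_B$. By (M1) and Cauchy's estimate, $\log h_\theta=\theta X+O(\ell^2|\theta|^2)$ for a real function $X$. The identity $\nu(h_\theta)=1$ for real $\theta$ gives $\nu(e^{\theta X})\le e^{C\ell^2\theta^2}$. Hence, after decreasing $\theta_0$, we have $\|h_\theta\|\le e^{C\ell^2|\theta|^2}$ for complex $|\theta|\le\theta_0$. This gives the bound on the jets.

Let $\mu_\theta$ be the Gibbs measure in $B'$, with any boundary condition extending the one on $W$. By the Schwarz lemma and (M1),
$$|\mu_\theta(g)|\lesssim\big((\ell|\theta|)^{n+1}+e^{-cr}\big)e^{C\ell^2|\theta|^2}\|g\|.\tag{A.1}$$
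The first term is absent if all the jets vanish.

Let $N'$ be the number of particles in $B'$. For an integer $k$, put $z=|k-\mu_0(N')|/r$. If $z\le c_1r$, choose a real $s=O(z/r)$ with $\mu_s(N')=k$. The local limit theorem [CM00b] gives $\mu_s(N'=k)\gtrsim1/r$.

Condition on all sites except a sparse sublattice of $B'$ away from $B$. The remaining sites are then independent, so for $|t|\le\pi$,
$$|\mu_s(e^{itN'})|\le e^{-cr^2t^2},\qquad|\mu_s(ge^{itN'})|\le e^{-cr^2t^2}\mu_s(|g|).$$
For $|t|\le\theta_0/2$, we also have $\mu_s(ge^{itN'})=\mu_s(e^{itN'})\,\mu_{s+it}(g)$. Fourier inversion and (A.1) give, for $C_0$ large,
$$|\mu_0(g\,|\,N'=k)|\lesssim\Big(\big(\tfrac\ell r(1+z)\big)^{n+1}+e^{-cr}\Big)e^{C(\ell z/r)^2}\|g\|.$$
By (M1), $z$ has Gaussian tails under $\mu_0$ in this range. So the right side has the claimed $L^2$ norm if $C_0$ is large.

Finally, given $\mathcal F_B$, the event $z>c_1r$ has probability at most $e^{C\ell^2-cr^2}$. By Jensen's inequality it contributes at most $e^{-cr^2}\|g\|^2$ to the squared norm. ∎

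### A.2 Proof of Proposition 1.3

We first show that $g_r=E[\partial_1u\,|\,\mathcal G_{\Lambda_r}]$ satisfies $\|g_r\|_\infty\lesssim e^{-cr}$.

Fix the boundary condition and the particle number $k$. By particle–hole symmetry, we may assume $1\le k\le|\Lambda_r|/2$. Choose the fugacity $z>0$ for which the mean particle number is $k$. The probability of exactly $k$ particles is then at least $c/r$ [CM00b].

For weak $H$, the cluster expansion around the product measure converges uniformly over complex fugacities $z'$ with $|z'|\le1/2$ or $\mathrm{Re}\,z'\ge0$. Its infinite-volume limit is translation invariant, so the mean of $\partial_1u$ at fugacity $z'$ is $O(e^{-cr})$. Now apply Fourier inversion on the circle $|z'|=z$. If $z\le1/2$, the whole circle lies in this region. Otherwise $z\asymp1$, and the left half of the circle contributes $O(e^{-cr^2})$, by the sublattice argument of Appendix A.1. This proves the claim.

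By (M3), and since all canonical probabilities are at least $e^{-Cr^2}$, the reversible exchange dynamics in $\Lambda_r$ mixes in time $O(r^4)$. Solving its Poisson equation, we write $g_{r-1}-g_r$ as the divergence of a local flow bounded by $Cr^4e^{-cr}$. Summing over $r$ gives $\partial_1u=\nabla^*\Phi$, where $\bar\Phi$ is bounded and quasi-local.

Put $c_b=e^{-\nabla_bH/2}+c\,\bar\Phi_b$ on nearest-neighbour bonds, with $c>0$ small enough that these rates are positive. The first summand is reversible. For local $F$ and every $\theta$,
$$\sum_b\nu_\theta(\bar\Phi_b\nabla_bF)=\sum_x\mathrm{Cov}_{\nu_\theta}((\partial_1u)_x,F)=0,$$
so every $\nu_\theta$ is invariant. The flux is
$$j=c\sum_xx\,\mathrm{Cov}_{\nu_\theta}(\eta_x,\partial_1u)=c\,\chi\,e_1.$$
The function $\chi(\rho)$ is analytic and positive on $(0,1)$, and tends to zero at both endpoints. It is therefore not affine, and the zeros of $\chi''$ are isolated. ∎
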